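\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\e{\varepsilon}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}

\title{Quasisymmetric uniformization of double suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double suspension of Mazur's homology $3$-sphere, with its polyhedral metric, is quasisymmetrically homeomorphic to the round sphere $\S^5$. The same holds for the boundary of every Mazur manifold, and for all higher suspensions. For these homology spheres, this gives a positive answer to a question of Siebenmann and Sullivan.
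\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which metric $n$-spheres are quasisymmetrically homeomorphic to the round sphere $\S^n$? Tukia and V\"ais\"al\"a \cite{TV1} answered this for $n=1$, and Bonk and Kleiner \cite{BK} for Ahlfors $2$-regular spheres of dimension $n=2$. In higher dimensions the question is not understood even for finite polyhedra.

The difficulty comes from suspensions. Let $H$ be a homology $3$-sphere. Its $(k+1)$-fold suspension $\Sigma^{k+1}H$ is the join $\S^k*H$. We triangulate both factors and give the join a piecewise flat metric, which is unique up to bi-Lipschitz equivalence. The next theorem was proved by Edwards, first for a homology sphere constructed by Mazur, and by Cannon in general.

\begin{theorem}[\cite{Ed,Ca}]\label{thm:EC}
For every $k\geq1$, the polyhedron $\Sigma^{k+1}H$ is homeomorphic to $\S^{k+4}$.
\end{theorem}

The complement of $\S^k$ in the join has fundamental group $\pi_1(H)$, whereas a Lipschitz image of $\S^k$ in $\S^{k+4}$ has simply connected complement. Siebenmann and Sullivan drew the following conclusion.

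\begin{theorem}[\cite{SS}]\label{thm:SS}
If $H$ is not simply connected, then $\Sigma^{k+1}H$ is not bi-Lipschitz homeomorphic to $\S^{k+4}$.
\end{theorem}

Quasiconformal maps can raise Hausdorff dimension, so this argument does not apply to them. Siebenmann and Sullivan asked in 1979 whether there is a quasiconformal, or equivalently a quasisymmetric, homeomorphism $\Sigma^2H\to\S^5$. The question is one of the problems of Heinonen and Semmes \cite{HS}; see the recent survey \cite{DPT}. For several related wild spheres the answer is negative, by work of Semmes \cite{Se}, Heinonen and Wu \cite{HW}, Pankka and Wu \cite{PW}, and Pankka and Vellis \cite{PV}. To our knowledge, the question itself had not been decided for any $H\neq\S^3$, with any number of suspensions.

A \emph{Mazur manifold} is a compact contractible smooth $4$-manifold made of one $0$-handle, one $1$-handle and one $2$-handle. Our main result is that the answer is positive for their boundaries.

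\begin{maintheorem}\label{thm:main}
Let $H$ be the boundary of a Mazur manifold. Then $\Sigma^2H$ is quasisymmetrically homeomorphic to $\S^5$. More generally, $\Sigma^{k+1}H$ is quasisymmetrically homeomorphic to $\S^{k+4}$ for every $k\geq1$.
\end{maintheorem}

The theorem covers Mazur's non-simply connected example \cite{Ma}, and hence Edwards' original double suspension. It also covers the Brieskorn spheres of types $(2,5,7)$, $(3,4,5)$ and $(2,3,13)$ \cite{AK}. It does not cover all homology spheres. In particular, we do not decide the question for the Poincar\'e dodecahedral sphere.

\begin{maincor}\label{cor:main}
For every $n\geq5$ there is a finite polyhedron that admits a quasisymmetric and bi-H\"older homeomorphism onto $\S^n$, but no bi-Lipschitz one.
\end{maincor}

The plan of the proof resembles that of Vellis' taming of wild Cantor sets \cite{Ve}. There, an extra coordinate is used to spread the linked pieces of a set over different heights, so that the set acquires nested neighborhoods of bounded shape. The quasiconformal map is then assembled from uniform quasisimilarities on the shells between consecutive neighborhoods. Here the extra coordinate runs along the suspension circle, and the neighborhoods are copies of $W\times\R$, where $W$ is the Mazur manifold. The main task is to re-embed $W\times\R$ in itself, with a product shell, by a map that contracts as much as we please while its distortion stays bounded.

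Several other ideas are borrowed. We use Giffen's shift-spun disc (see \cite{Da,AG}), Nash's twists \cite{Na}, the gluing argument of Cheeger and Kister \cite{CK}, and a version of the plus construction based on an invisible subgroup in the sense of Levine \cite{Le}.

Definitions and quoted results are collected in \textsection\ref{sec:prelim}, and three approximation results are proved in \textsection\ref{sec:approx}. The re-embedding is constructed in \textsection\ref{sec:shrink}. Theorem \ref{thm:main} and Corollary \ref{cor:main} follow in \textsection\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

An embedding $f$ between metric spaces is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $d(x,a)\leq t\,d(x,b)$ implies $d(fx,fa)\leq\eta(t)\,d(fx,fb)$. A locally quasisymmetric embedding of a compact space is quasisymmetric. A quasisymmetric homeomorphism between compact connected spaces is bi-H\"older. For both facts see \cite{TV1}.

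\subsection{Mazur manifolds}\label{sec:mazur}

Let $S^1=\R/\Z$ and $N=S^1\times S^2$, with product metric $g_N$. We write points of $N$ as $p=(\theta,v)$. Fix a smooth knot $\kappa:S^1\to N$ that winds once around $S^1$, so that
\[ \theta(\kappa(s))=s+\delta(s) \]
for a smooth function $\delta:S^1\to\R$. Fix a tubular neighborhood $S^1\times B^2$ of $\kappa$, and let $E$ be the closure of its complement. Let $\Delta$ be a disc bounded by $S^1$, and set
\[ H=E\cup(\Delta\times\partial B^2),\qquad V=(H\times[0,1])\cup(\Delta\times B^2), \]
where $\Delta\times B^2$ is attached to $H\times\{0\}$. Then $V$ is a cobordism from $N$ to $H$, and $W=(S^1\times B^3)\cup_N V$ is the general Mazur manifold. Since $W\times[0,1]$ is a $5$-ball, the double of $W$ is $\S^4$ \cite{Ma}. We regard $W$ as a smooth domain in $\R^4$. Let $W\supset W_1\supset W_2\supset W_3$ be obtained by removing successive open collars.

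Let $\tilde E\subset\R\times S^2$ be the infinite cyclic cover of $E$. The preimage $\tilde\kappa$ of $\kappa$ is a line joining the two ends of $\R\times S^2$. Thus $\inte\tilde E$ is homeomorphic to the complement of an arc in $\S^3$. By Alexander duality and van Kampen's theorem,
\begin{equation}\label{eq:acyclic}
\text{$\tilde E$ is acyclic, and $\pi_1(\tilde E)$ is normally generated by a meridian of $\tilde\kappa$.}
\end{equation}

Define $\gamma:N\times(-\infty,0]\to S^1\times(B^3\setminus\{0\})$ by $\gamma(\theta,v,h)=(\theta+h,e^hv)$. \emph{Giffen's disc} is the compact set
\[ D=\Delta\cup\gamma(\kappa\times(-\infty,0])\cup(S^1\times\{0\})\subset\inte W. \]
Away from the circle $S^1\times\{0\}$ it is a smooth open disc.

\subsection{Bounded geometry}\label{sec:bg}

We work with families of Riemannian manifolds indexed by a large parameter $R$. The words \emph{uniform} and \emph{bounded} refer to constants that depend neither on $R$ nor on the location.

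A family of complete manifolds has \emph{bounded geometry} if the injectivity radius is bounded below, and the curvature and each of its derivatives are bounded. A diffeomorphism is \emph{uniform} if it and its inverse have bounded derivatives of each order. Two metrics are \emph{equivalent} if the identity is uniform. A submanifold is \emph{uniform} if it has a uniform tubular neighborhood of fixed radius.

By the Cheeger--Gromov theorem, every pointed sequence from a family of bounded geometry has a smoothly convergent subsequence. We call its limit a \emph{limit} of the family. Uniform submanifolds and uniformly Lipschitz maps converge along a further subsequence. Cutting along uniform hypersurfaces and regluing by uniform diffeomorphisms preserves bounded geometry and commutes with limits. Corners are always rounded by fixed local models.

A family is \emph{uniformly contractible} if for each $r$ there is $r'$ such that every ball $B(x,r)$ contracts in $B(x,r')$.

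\begin{lemma}\label{lem:limits}
A family of bounded geometry whose limits are all contractible is uniformly contractible.
\end{lemma}

\begin{proof}
Otherwise there are balls $B(x_i,r)$ that do not contract in $B(x_i,i)$. In a limit based at the points $x_i$, the closed ball of radius $r+1$ contracts inside a compact set. This contraction transfers to the approximating manifolds, a contradiction.
\end{proof}

\begin{lemma}\label{lem:gp}
Let $d\in\{1,2\}$. In $5$-manifolds of bounded geometry, consider uniformly Lipschitz maps of $S^d$, boundedly many of which meet any unit ball. They can be approximated, to any fixed accuracy, by disjoint embeddings whose union is a uniform submanifold.
\end{lemma}

\begin{proof}
Color the maps with boundedly many colors so that maps of one color are far apart, and treat one color at a time. Near a given map, the metric, the map and the spheres already placed range over a precompact set of configurations. Since $2d<5$, general position gives a suitable embedding for each configuration in the closure, and this embedding also serves for all nearby configurations. So finitely many choices suffice for each color.
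\end{proof}

\subsection{Results from topology}

A map $\Phi:M\to Z$ is a \emph{$\delta$-equivalence} if it has a homotopy inverse for which the tracks of both homotopies, measured in $Z$, have diameter less than $\delta$. Besides the $s$-cobordism theorem for cobordisms of dimension $6$, we use the following four results.

\begin{theorem}[Chapman--Ferry \cite{CF}]\label{thm:CF}
For each $\e>0$ there is $\delta>0$ such that every $\delta$-equivalence from a closed topological $5$-manifold to $\S^5$ is $\e$-close to a homeomorphism.
\end{theorem}

\begin{theorem}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}]\label{thm:EK}
Let $A\subset O\subset\R^n$, with $A$ compact and $O$ open. Every embedding $g:O\to\R^n$ close enough to the inclusion agrees on $A$ with a homeomorphism $\hat g$ of $\R^n$ supported in a fixed compact subset of $O$. The assignment $g\mapsto\hat g$ is continuous and sends the inclusion to the identity.
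\end{theorem}

\begin{theorem}[Kirby--Siebenmann {\cite[Essays I, IV, V]{KS}}]\label{thm:KS}
Let $O\subset\R^5$ be open, and let $A\subset O$ be a closed subpolyhedron with $H^3(O,A;\Z/2)=0$. A topological embedding $O\to\R^5$ that is a local diffeomorphism near $A$ can be approximated by smooth embeddings that agree with it near $A$.
\end{theorem}

\begin{theorem}[Sullivan \cite{Su}; see {\cite[\textsection4]{TV2}}]\label{thm:Su}
Let $n\geq5$. A homeomorphism between Lipschitz $n$-manifolds without boundary that is locally bi-Lipschitz near a closed set can be approximated by locally bi-Lipschitz homeomorphisms that agree with it near that set. The same holds for quasiconformal manifolds and locally quasiconformal homeomorphisms.
\end{theorem}

\section{Uniform approximation results}\label{sec:approx}

The first result recognizes $\R^5$, with uniform control. A family of embeddings is called \emph{precompact} if its closure in the space of embeddings is compact.

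\begin{proposition}\label{prop:recognize}
Let $M$ range over a uniformly contractible family of bounded geometry. Suppose that each $M$ is homeomorphic to $\R^5$ and has a uniform quasi-isometry $\Phi:M\to\R^5$. Suppose that $\Z$ acts isometrically on $M$, and that $\Phi$ carries this action to the integer translations of the last coordinate. Suppose also that $M$ contains a copy of an invariant open set $O\subset\R^5$, with the Euclidean metric, on which $\Phi=\id$.

Then there are uniform constants $C$ and $q\in\N$, and homeomorphisms $\Psi:\R^5\to M$, such that
\begin{enumerate}
\item $\Psi$ commutes with $q\Z$, and $|\Phi\circ\Psi-\id|\leq C$;
\item $\Psi(x)=x$ whenever $B(x,C)\subset O$;
\item $\Psi$ and $\Psi^{-1}$ have a uniform modulus of continuity.
\end{enumerate}
\end{proposition}

\begin{proof}
After a bounded perturbation, $\Phi$ is uniformly Lipschitz. Using uniform contractibility and induction over skeleta, we find a homotopy inverse and homotopies with bounded tracks.

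Fix a small $\e>0$, and tile $\R^5$ by cubes $Q$ of large integer side $p$. Move the center of $Q$ to the origin, divide by $p$, and pass to one-point compactifications. Then $\Phi$ becomes a $(C/p)$-equivalence from a topological $5$-sphere to $\S^5$. For a uniform choice of $p$, Theorem \ref{thm:CF} gives embeddings
\[ \psi_Q:5Q\to M,\qquad |\Phi\circ\psi_Q-\id|\leq\e p,\qquad \psi_Q(5Q)\supset\Phi^{-1}(4Q). \]
By compactness, large balls around the sets $\Phi^{-1}(Q)$ fall into finitely many classes, up to $2$-bi-Lipschitz diffeomorphisms that change the recentered map $\Phi$ by at most $1$. We choose one chart for each class and transport it. Thus the charts $\psi_Q$ and their inverses have a uniform modulus of continuity.

Color the cubes periodically with $6^5$ colors, so that the cubes $5Q$ of one color are disjoint. Begin with $\Psi=\id$ near all cubes with $5Q\subset O$, and treat one color at a time. Suppose that $\Psi$ is an embedding of a neighborhood of the cubes already treated, and let $Q$ be a new cube. On the part of $3Q$ where it is defined, $\psi_Q^{-1}\circ\Psi$ is close to the identity at scale $p$. Shrink the neighborhood by a fixed amount. Theorem \ref{thm:EK} gives a homeomorphism $\hat g$ close to the identity such that $\psi_Q\circ\hat g=\Psi$ on the part of the smaller neighborhood that lies in $\frac52Q$. Extend $\Psi$ over $2Q$ by $\psi_Q\circ\hat g$.

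Two points with the same image are close at scale $p$, so they lie in a region where $\Psi$ is given by a single embedding. Hence the extension is injective. The number of rounds and of local configurations of cubes is bounded, so one value of $\e$ serves throughout. The continuity in Theorem \ref{thm:EK} keeps all transition maps in precompact families, which gives (3). The final map is proper and open, hence onto. All choices can be made invariant under $6p\Z$.
\end{proof}

Next we smooth a tube. A map defined on $W_1\times\R$ is \emph{periodic} if it carries some integer translation of the last coordinate to a translation of the last coordinate.

\begin{lemma}\label{lem:smooth}
Consider periodic embeddings $\tau:W_1\times\R\to\R^5$ whose restrictions to the sets $W_1\times[i-2,i+2]$, $i\in\Z$, form a precompact family up to translations. For each $\tau$ there is a periodic homeomorphism $\chi$ of $W_1\times\R$, equal to the identity near the boundary and of bounded displacement, such that $\tau\circ\chi$ is a uniform smooth embedding near $W_3\times\R$.
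\end{lemma}

\begin{proof}
Normalize the restrictions by integer translations of source and target. By Theorem \ref{thm:KS} and compactness, there is a finite list of smooth embeddings that approximate all restrictions to $\inte W_1\times(i-\frac12,i+\frac12)$ as closely as we wish. By Theorem \ref{thm:EK}, we may precompose $\tau$ so that it equals an integer translate of a listed embedding on each $W_2\times[i-\frac14,i+\frac14]$. The family remains precompact.

The restrictions to $\inte W_2\times(i-\frac18,i+\frac98)$ now take finitely many forms on the two end slabs $|t-i|\leq\frac18$ and $|t-i-1|\leq\frac18$. Since $W$ is contractible, the third cohomology relative to these slabs vanishes. So there is a second finite list of smooth embeddings such that each restriction is close to a member $g$ and equal to it on the end slabs. Take $\tau^{-1}\circ g$ near $W_3\times[i,i+1]$, take the identity near $\partial(W_2\times[i,i+1])$, and apply Theorem \ref{thm:EK}. We obtain a homeomorphism of $W_2\times[i,i+1]$, fixed near the boundary, after which $\tau=g$ near $W_3\times[i,i+1]$. We make all choices periodically. The bounds are uniform because the lists are finite.
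\end{proof}

The last result will stop distortion from accumulating when we iterate. Let $n=k+4$ and $T=W\times\R^k$. The \emph{distortion} of a smooth embedding $f:T\to\R^n$ at a point is $\|Df\|\,\|(Df)^{-1}\|$. We call $f$ \emph{$A$-regular} if, at every point, its distortion is at most $A$ and $\|D^2f\|\leq A\|Df\|$.

\begin{lemma}\label{lem:nash}
For every $A$ there are $A'$ and a neighborhood $O$ of $D$ with the following property. If $f$ is $A$-regular, then there is a diffeomorphism $h$ of $T$, equal to the identity near $\partial T$, such that
\begin{enumerate}
\item $|h-\id|$, $\|Dh\|$, $\|(Dh)^{-1}\|$ and $\|D^2h\|$ are at most $A'$;
\item $f\circ h$ has distortion at most $3$ on $O\times\R^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_0$ be the Euclidean metric and $g=f^*g_0$. Let $\sigma\subset\inte T$ be a smooth cell of codimension at least $2$, and let $a$ be a smooth function with compact support in the interior of $\sigma$. We claim that some diffeomorphism $h$, supported arbitrarily near $\supp a$, makes $h^*g$ arbitrarily close to $g+a^2g_0$ at all points of $\sigma$. Here both are regarded as quadratic forms on $\R^n$.

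Put $u=f|_\sigma$ and choose orthonormal normal fields $\nu_1,\nu_2$ along $u$. For large $\omega$, Nash's twist
\[ u+\omega^{-1}a\,\big(\cos(\omega x_1)\nu_1+\sin(\omega x_1)\nu_2\big) \]
adds $a^2dx_1^2+O(\omega^{-1})$ to the induced metric. It is a small section of the normal bundle, so it is produced by an ambient diffeomorphism supported near $u(\supp a)$. Repeating this for $x_2,\dots,x_n$ proves the claim for vectors tangent to $\sigma$.

Change the target form slightly so that the two forms agree exactly on $T\sigma$. Choose a frame of $\R^n$ along $\sigma$ that begins with a frame of $T\sigma$. By Gram--Schmidt, a unique triangular matrix with positive diagonal carries one form to the other. It is the identity on $T\sigma$, and it is the identity matrix wherever the forms agree. Such matrices form a convex set. By uniqueness of tubular neighborhoods, this field of matrices is the derivative along $\sigma$ of a diffeomorphism that fixes $\sigma$ and is supported near $\supp a$. The claim follows.

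Suppose now that the distortion is less than $K$ on a neighborhood $O'$ of a closed set $Z$, where $K\geq2$ and $\sigma\cap Z=\partial\sigma$. Take $a$ very large on $\sigma\setminus O'$. Adding a nonnegative multiple of $g_0$ never increases distortion, and adding a large multiple makes it less than $2$. So the claim makes the distortion less than $K$ near $Z\cup\sigma$.

We apply this step to $\Z^k$-invariant cell decompositions, treating all cells of one dimension at once with disjoint supports. Start with $Z=\emptyset$ and the cells of $(S^1\times\{0\})\times\R^k$. Next choose a smooth closed disc $D'\subset D\setminus(S^1\times\{0\})$ so large that $(D\setminus\inte D')\times\R^k$ lies in the neighborhood obtained. Take this set as $Z$, and treat the interior cells of $D'\times\R^k$. There are $2k+5$ rounds in all.

It remains to make each round uniform. Up to translations and constant factors, the metrics $g$ near the cells form a precompact family in $C^0$. If two metrics agree up to a factor $1+\e$, then so do their pullbacks by any $h$. Hence finitely many diffeomorphisms suffice in each round, provided that we let $K$ increase by a small fixed amount. This gives uniform derivative bounds and uniform neighborhoods for the next round. Starting from $K=2$, we end with $K\leq3$.
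\end{proof}

\section{Shrinking with bounded distortion}\label{sec:shrink}

Let $\iota:W\to W_3$ be a diffeomorphism that pushes along the collar. This section is devoted to the following proposition.

\begin{proposition}\label{prop:shrink}
There is $C$ such that, for arbitrarily large $R$, there are $\Lambda\geq R$ and a periodic bi-Lipschitz homeomorphism $\hat e$ of $W\times\R$ with these properties.
\begin{enumerate}
\item $\hat e(w,t)=(w,t/\Lambda)$ for $w\in\partial W$.
\item The embedding $e(w,t)=\hat e(\iota(w),t)$ is smooth, and
\[ \|De\|\leq C/R,\qquad \|(De)^{-1}\|\leq CR,\qquad \|D^2e\|\leq C/R. \]
\item The point $e(w,t)$ lies within distance $C/R$ of $D\times\{t/\Lambda\}$.
\end{enumerate}
The bi-Lipschitz constant of $\hat e$ may depend on $R$, but $C$ does not.
\end{proposition}

Instead of moving $W\times\R$, we change the metric around it. We first give $\R^4$ a metric that is Euclidean at large scales, and in which the dilated copy $RW$ is a collar attached to a copy of $W$ of unit size. This metric has no local homology, but it has local fundamental group along $RD$. We then use the extra coordinate to lead the small tube $W\times\R$ past every point of $RD\times\R$. Finally, we kill the local fundamental group by surgeries that do not change the topology of the complement of the tube. Proposition \ref{prop:recognize} identifies the result with $\R^5$.

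\subsection{A new metric on $\R^4$}

Let $R=e^m$, with $m$ a large integer. Use the map $(p,h)\mapsto R\gamma(p,h-m)$ to regard $N\times(-\infty,m]$ as a subset of $RW$. Put
\[ \phi=\theta+h\in S^1, \]
so that $(p,\phi)$ are local coordinates. On $N\times[0,m]$, the Euclidean metric is equivalent to $R^2d\phi^2+e^{2h}(dh^2+dv^2)$. Since $dh=d\phi-d\theta$ and $e^h\leq R$, it is also equivalent to
\begin{equation}\label{eq:outer}
R^2d\phi^2+e^{2h}g_N.
\end{equation}
Delete from $\R^4$ the set $\{h<0\}$ together with the circle that it surrounds. In its place attach $N\times[1-R,0]$, with the metric
\begin{equation}\label{eq:inner}
(R+h)^2d\phi^2+g_N.
\end{equation}
Near the end $h=1-R$ this metric does not depend on $R$. Close that end with a copy of $V\cup_HW$ carrying a fixed metric. We call this last copy of $W$ the \emph{core}.

The resulting manifold $\hat X$ contains the $2$-sphere
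\[ S=R\Delta\cup(\kappa\times[1-R,m])\cup\Delta. \]
Both \eqref{eq:outer} and \eqref{eq:inner} have the form $a^2d\phi^2+b^2g_N$, where $a\geq b\geq1$ and the functions $\log a$ and $\log b$ have bounded derivatives. In the coordinates $(p,\phi)$, the sphere $S$ is given by $p\in\kappa$. Hence $\hat X$ has bounded geometry, and $S$ has a uniform tubular neighborhood $S\times B^2$. We take it inside the neighborhood fixed in \textsection\ref{sec:mazur}.

To find the shape of $S$, put $u=h+\delta(s)$ at the point $(\kappa(s),h)$. Then $\phi=s+u$, so $(\phi,u)$ are coordinates on the cylindrical part of $S$, and $|u-h|$ is bounded. The induced metric is equivalent to $a^2d\phi^2+b^2ds^2$, and therefore to $a^2d\phi^2+b^2du^2$. The circle $u=0$ cuts $S$ into discs $S_-$ and $S_+$, and each is uniformly diffeomorphic to the flat disc $B^2(R)$ of radius $R$. Indeed, use the polar angle $2\pi\phi$ and the polar radius
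\[ R+u\quad\text{on $S_-$},\qquad R+1-e^u\quad\text{on $S_+$}, \]
for $C-R\leq u\leq m-C$, with $C$ a large constant. What remains of $S_-$ is a disc of fixed shape, and what remains of $S_+$ is a fixed disc dilated by $R$. The same coordinates identify $S_+$ with the part $u\geq0$ of $RD$.

Thus $S$ is uniformly diffeomorphic to the boundary of the thin $3$-ball $\Pi=B^2(R)\times[0,1]$, with $S_\pm$ going to its two faces. Define
\[ X=\big(\hat X\setminus(S\times\inte B^2)\big)\cup(\Pi\times\partial B^2). \]
These manifolds have bounded geometry. The circles $\{x\}\times\partial B^2$ are called \emph{meridians}.

\begin{lemma}\label{lem:X}
The manifolds $X$ have the following properties.
\begin{enumerate}
\item The region between the core and $\partial(RW)$ is a product $H\times[0,1]$, compatibly with the given identifications of its two ends with $H$.
\item $X$ agrees with $\R^4$ outside a bounded neighborhood of $RD$. The identity there extends to a uniform quasi-isometry $X\to\R^4$ that sends the rest of $X$ to a bounded neighborhood of $RD$.
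\item Every limit of $X$ is acyclic. Its fundamental group is trivial or is normally generated by any one meridian.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may remove the full tubular neighborhood of $S$ given by \textsection\ref{sec:mazur}. What is left of the region is two copies of $H\times[0,1]$ joined by $E\times[1-R,m]$. The piece glued in is $\Delta\times[1-R,m]\times\partial B^2$, and it completes the product.

For (2), map $\Pi\times\partial B^2$ to $S_+\subset RD$ by projection. Map $(p,h)$ with $h\leq0$ to the point of $S_+$ with polar radius $R+h$ and angle $2\pi\phi$, and map the cap $V\cup W$ to the center of $S_+$. On the remaining part of $X$, which is a subset of $\R^4$, use the identity. These maps are uniformly Lipschitz, and they agree up to a bounded error where their domains meet. The Euclidean part is coarsely dense in $X$. Its path metric is uniformly quasi-isometric to the Euclidean one, because we removed only thin tubes around a uniform circle and a uniform surface. This proves (2).

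For (3), note that $X$ is homeomorphic to $\R^4$ by (1), so we may assume that $R\to\infty$. If the base points move away from $\Pi\times\partial B^2$, the limit is $\R^4$. Otherwise we may take them in $\Pi\times\partial B^2$, and there are three cases.

\emph{Case 1.} The base points move away from both the center and the rim of $\Pi$. In \eqref{eq:inner} we have $a\to\infty$, so $\phi$ becomes constant on bounded sets and $-h$ becomes a real lift of $\theta$. The side of $S_-$ therefore converges to a copy of $\tilde E\times\R$. The side of $S_+$ converges to the complement in $\R^4$ of a tube around a plane. Together with the limit of $\Pi\times\partial B^2$, this is an open collar attached to $\partial\tilde E\times\R$. So the limit is homotopy equivalent to $\tilde E$.

\emph{Case 2.} The base points stay near the rim. Then $(\hat X,S)$ converges to a copy of $(\R\times S^2,\tilde\kappa)\times\R$. The ball $\Pi$ converges to a half-slab, which deformation retracts to its boundary. Again the limit is homotopy equivalent to $\tilde E$.

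\emph{Case 3.} The base points stay near the center. The side of $S_-$ converges to $W\cup(H\times[0,1])\cup(E\times[0,\infty))$, and the rest is an open collar as in Case 1. The limit deformation retracts to $W$.

In each case (3) follows from \eqref{eq:acyclic} or from the contractibility of $W$.
\end{proof}

\subsection{Leading the core along the disc}

Fix $p_0\in\inte E$, a lift $\tilde p_0\in\tilde E$, and a meridian $\mu\in\pi_1(\tilde E,\tilde p_0)$. By \eqref{eq:acyclic},
\begin{equation}\label{eq:mu}
\mu=\prod_i[a_i,b_i],
\end{equation}
where all $a_i$ and $b_i$ are products of conjugates of $\mu^{\pm1}$. Choose a compact connected polyhedron $K\subset\tilde E$, containing $\tilde p_0$, so large that all of this holds in $\pi_1(K)$. Let $\tilde\theta:\tilde E\to\R$ be the lift of $\theta-\theta(p_0)$ that vanishes at $\tilde p_0$, and let $h_0=1+\max_K|\tilde\theta|$.

Extend the coordinate $h$ through the collar in the cap $V$. Then $E\times[-R,0]\subset X$, and $E\times\{-R\}$ lies on the boundary of the core. Consider the arc
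\[ L=\{p_0\}\times[-R,-h_0]. \]
It is given by $p=p_0$ in the coordinates $(p,\phi)$, so it is uniform. Moving $p$ with $\phi$ fixed shows that $L$ passes within bounded distance of every point of $E\times[-R,0]$, and hence of every meridian. Its image in $B^2(R)$ is an Archimedean spiral, and its length $\ell$ is comparable to $R^2$. Let $\sigma\in[0,\ell]$ be arc length on $L$, measured from the core.

Put $M_1=X\times\R$. We place one copy of $L$ at each integer height $t=j$, and modify $M_1$ in two steps.

First, remove the interior of the tube $W\times\R$. For each $j\in\Z$, attach a \emph{flap}
\[ H\times[0,\ell+1]\times[j-\tfrac14,j+\tfrac14] \]
to the boundary $H\times\R$ along $H\times\{0\}\times[j-\frac14,j+\frac14]$. The new boundary is the product of $H$ with a periodic curve. Parametrize this curve with constant speed between $1$ and $2$, so that one period has integer parameter length $\Lambda_0$. Glue $W\times\R$ back in by this parametrization, and call it the \emph{long core}.

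Second, the arc $L\times\{j\}$ continues into the flap as $\{p_0\}\times[0,\ell]\times\{j\}$. The combined arc has a thin uniform neighborhood $B^4\times[-\ell,\ell]$, lying in $|t-j|<\frac1{10}$. Remove its interior and identify the boundary points $(y,\sigma)$ and $(y,-\sigma)$.

Call the result $M_2$. It has bounded geometry and an isometric $\Z$-action. It is uniformly quasi-isometric to $M_1$, since the second step sews each flap to its copy of $L$. Let $U_2$ be the region between the long core and $\partial(RW)\times\R$.

\begin{lemma}\label{lem:M2}
\begin{enumerate}
\item There is an equivariant homeomorphism $H\times[0,1]\times\R\to U_2$ that is the parametrization of the boundary of the long core at one end and is $(w,t)\mapsto(Rw,t/\Lambda_0)$ at the other.
\item The limits of $M_2$ satisfy Lemma \ref{lem:X}(3).
\end{enumerate}
\end{lemma}

\begin{proof}
After the first step, the region is the product of $H$ with a periodic strip, by Lemma \ref{lem:X}(1). The second step removes open $5$-balls and folds their boundaries by a reflection. This is the same as collapsing a family of parallel chords in each ball, and it does not change the homeomorphism type. This proves (1).

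The manifolds $M_1$ and $M_2$ differ only in one region of each. In $M_1$ it is $W\times\R$ with the tubes $B^4\times[0,\ell]$ attached. In $M_2$ it is the long core together with what remains of the flaps. Both are assembled from contractible pieces along contractible cross-sections, in the pattern of the same comb-shaped tree. Indeed, the cross-section of a tooth in $M_2$ is the double of $W$ minus an open $4$-ball. The piece at its base retracts to this cross-section, and the piece at its tip retracts to $W$.

Thus, in corresponding limits, the components of both regions are contractible, and collapsing them to points gives the same space. So the limits are homotopy equivalent, by a map that preserves meridians.
\end{proof}

\subsection{Killing the local fundamental group}

A meridian is in general essential in $U_2$, so we cannot kill it there. We will instead identify it with a loop on the nearby long core. The next lemma lets us do so without creating homology.

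Let $\pi=\pi_1(H,p_0)$ and $G=\pi_1(K)*\pi$. Let $\rho:G\to\pi\subset G$ be the retraction induced by $K\to E\subset H$.

\begin{lemma}\label{lem:group}
There are $r_1,\dots,r_d\in\ker\rho$, with $r_1=\mu\rho(\mu)^{-1}$, whose normal closure $P$ satisfies $P=[G,P]$.
\end{lemma}

\begin{proof}
Besides $r_1$, take the elements $[\rho(w)^{-1}w,g]$, where $w$ and $g$ run over finite generating sets of $\pi_1(K)$ and $\pi$. We compute in $G/[G,P]$, where the image of $P$ is central.

For each generator $w$, the map $g\mapsto[\rho(w)^{-1}w,g]$ is a homomorphism from $\pi$ to the center. It is trivial because $\pi$ is perfect. So $w$ and $\rho(w)$ act in the same way on the image of $\pi$ by conjugation, and this extends to all $w\in\pi_1(K)$. Now $\mu$ and $\rho(\mu)$ differ by a central element. Hence the same is true of $a_i$ and $\rho(a_i)$, and of $b_i$ and $\rho(b_i)$. By \eqref{eq:mu}, $\mu=\rho(\mu)$. Thus every $r_i$ lies in $[G,P]$.
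\end{proof}

Let $Y$ be the union of $K$, $H$ and an interval joining $\tilde p_0$ to $p_0$, so that $\pi_1(Y)=G$. Represent the $r_i$ by loops, and attach $2$-cells along them to obtain $Y^*$. By Lemma \ref{lem:group}, each $r_i$ is a product of conjugates of the $r_l^{\pm1}$ in which every $r_l$ has total exponent zero. Therefore
\begin{equation}\label{eq:disc}
\text{$r_i$ bounds a singular disc $\Omega_i$ in $Y^*$ whose class in $H_2(Y^*,Y)$ is zero.}
\end{equation}

For each $j\in\Z$ we define maps $F_\sigma:Y\to U_2$, for $0\leq\sigma\leq\ell$. Let $(p_0,h)$ be the point of $L$ with parameter $\sigma$. For $\tilde p\in K$ lying over $p\in E$, put
\[ F_\sigma(\tilde p)=\big(p,\ \max\{h-\tilde\theta(\tilde p),-R\},\ j+\tfrac15\big). \]
Map $H$ to $H\times\{\sigma\}\times\{j+\frac15\}$ in the flap. Map the interval to the path that descends in $t$ to the seam made in the second step, crosses it, and ascends in the flap.

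The map $(y,\sigma)\mapsto F_\sigma(y)$ is uniformly Lipschitz. To see this, note that away from a bounded neighborhood of the base of the flap, $\phi(F_\sigma(\tilde p))=\theta(p_0)+h$ does not depend on $\tilde p$, and apply \eqref{eq:inner}. Also, $F_\sigma(\mu)$ is freely homotopic to a meridian within a bounded set. The map $F_0$ is boundedly homotopic to a map into $H\times\{0\}\times\{j+\frac15\}$ that induces $\rho$. So $F_0$ extends to a uniformly Lipschitz map $Y^*\to U_2$.

For all $j$, all $i$, and all integers $1\leq\sigma\leq\ell$, attach a $2$-cell $c_{i,\sigma}$ to $U_2$ along $F_\sigma(r_i)$. We omit $j$ from the notation. Then $F_\sigma$ extends over $Y^*$ by means of these cells. Define the singular $2$-sphere
\begin{equation}\label{eq:sphere}
s_{i,\sigma}=c_{i,\sigma}\ \cup\bigcup_{\sigma-1\leq\sigma'\leq\sigma}F_{\sigma'}(r_i)\ \cup\ F_{\sigma-1}(\Omega_i).
\end{equation}
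It has bounded size. It passes once over $c_{i,\sigma}$, and otherwise only over cells with index $\sigma-1$. By \eqref{eq:disc}, its integral incidence numbers with those other cells vanish.

We realize these cells by handles, working modulo $\Z$. By Lemma \ref{lem:M2}(1), $U_2/\Z$ is a spin manifold. Use Lemma \ref{lem:gp} to embed the loops $F_\sigma(r_i)$ disjointly and uniformly in its interior. Attach $2$-handles to $M_2\times[0,1]$ along them, with framings over which the spin structure extends. The spheres \eqref{eq:sphere} can be moved into the new boundary: make them miss the attaching circles, and use parallel copies of the cores of the handles. By the compactness argument of Lemma \ref{lem:gp}, they remain uniformly Lipschitz, and that lemma embeds them disjointly and uniformly. Their normal bundles are trivial, since they are spin bundles of rank $3$ over $S^2$. Attach $3$-handles along them. All framings can be taken from finitely many local models.

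Let $\mathcal T$ be the resulting cobordism, from $M_2$ to a manifold $M_3$. The surgeries have bounded size and density, and they miss the long core. So $M_3$ has bounded geometry, is uniformly quasi-isometric to $M_2$, and contains the long core. Let $U_3$ be the region that replaces $U_2$.

\begin{lemma}\label{lem:M3}
\begin{enumerate}
\item There is an equivariant diffeomorphism $U_2\to U_3$ that is the identity near the boundary.
\item The family $M_3$ is uniformly contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), consider the compact $6$-dimensional cobordism from $U_2/\Z$ to $U_3/\Z$. It is a product near the boundary. Each attaching loop is homotopic in $U_2$ to some $F_0(r_i)$, so it is null-homotopic. Seen from the other end, the handles have indices $3$ and $4$. Hence both inclusions induce isomorphisms of fundamental groups. Order the handles by $\sigma$. By \eqref{eq:sphere}, the incidence matrix over the group ring is triangular, with diagonal entries $1$ for suitable lifts and orientations. So the cobordism is an $h$-cobordism with zero Whitehead torsion, and the $s$-cobordism theorem gives (1).

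For (2), let $M_3^\infty$ be a limit. Let $M_2^\infty$ and $\mathcal T^\infty$ be the corresponding limits. Then $\mathcal T^\infty$ is obtained from $M_2^\infty\times[0,1]$ by attaching a locally finite family of $2$- and $3$-handles. These still come in pairs, and their integral incidence matrix is the identity. The matrix of the dual handles is its transpose. Hence
\[ H_*(\mathcal T^\infty,M_2^\infty)=0=H_*(\mathcal T^\infty,M_3^\infty), \]
and $M_3^\infty$ is acyclic by Lemma \ref{lem:M2}(2).

Moreover, $\pi_1(M_3^\infty)=\pi_1(\mathcal T^\infty)$ is the quotient of $\pi_1(M_2^\infty)$ by the attaching loops. Suppose that $\pi_1(M_2^\infty)\neq1$. Then $M_2^\infty$ contains a meridian. Since $L$ passes near every meridian, the limit contains one of the maps $F_\sigma$, with $\sigma$ a positive integer, together with its handles. The relation $r_1$ identifies the meridian $F_\sigma(\mu)$ with $F_\sigma(\rho(\mu))$. The latter loop slides across the flap into a copy of $W$ in the long core, where it contracts. By Lemma \ref{lem:M2}(2), the quotient is trivial.

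So every limit is contractible, and Lemma \ref{lem:limits} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shrink}]
By Lemmas \ref{lem:M2}(1) and \ref{lem:M3}(1), there is a homeomorphism $\Theta:\R^5\to M_3$ with three properties. It carries translation by $\Lambda_0$ to the generator of $\Z$. On $W_1\times\R$ it is the product parametrization of the long core, through a fixed diffeomorphism $W_1\to W$. For $w$ outside $W$ or near $\partial W$, it is given by $\Theta(w,t)=(Rw,t/\Lambda_0)$.

By Lemmas \ref{lem:X}(2) and \ref{lem:M3}(2), Proposition \ref{prop:recognize} applies to $M_3$, with $O$ the complement of a bounded neighborhood of $RD\times\R$. Put $\tau=\Psi^{-1}\circ\Theta$. For large $R$, this is a periodic homeomorphism $W\times\R\to RW\times\R$ that equals $\Theta$ near the boundary. For $w\in W_1$, the point $\tau(w,t)$ lies within bounded distance of $RD\times\{t/\Lambda_0\}$.

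The long core is parametrized uniformly, and $\Psi^{\pm1}$ have a uniform modulus of continuity. So Lemma \ref{lem:smooth} applies, and we may assume that $\tau$ is a uniform smooth embedding near $W_3\times\R$. Now pass to the compact quotients by a period and apply Theorem \ref{thm:Su} in their interiors. This makes $\tau$ bi-Lipschitz, without changing it near $W_3\times\R$ or near the boundary. Take $\hat e=\tau/R$ and $\Lambda=R\Lambda_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:proof}

Let $n=k+4$ and $T=W\times\R^k$. Let $C(H)$ be the metric cone over $H$. We write points of $C(H)\times\R^k$ as $(w,r,x)$, where $w\in H$ and $r$ is the distance to the vertex. Theorem \ref{thm:main} will follow from its local version.

\begin{theorem}\label{thm:local}
Every point of $\{r=0\}$ has a neighborhood in $C(H)\times\R^k$ that embeds quasisymmetrically in $\R^n$.
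\end{theorem}

\begin{proof}
For $i\geq0$, let $\hat e_i$ be the homeomorphism of $T$ that acts by $\hat e$ on $W$ and on the coordinate of $\R^k$ with index $i\bmod k$, and divides the other coordinates by $R$. Put $e_i(w,x)=\hat e_i(\iota(w),x)$. On $\partial T$ we have $\hat e_i(w,x)=(w,L_ix)$ for a diagonal matrix $L_i$. After increasing $C$, the maps $e_i$ satisfy the bounds of Proposition \ref{prop:shrink}(2).

Set $A=3C^2$, and let $A'$ and $O$ be given by Lemma \ref{lem:nash}. These do not depend on $R$. Take $R$ so large that $e_i(T)\subset O\times\R^k$. Starting from $f_0=\id$, define
\[ f_{i+1}=f_i\circ h_i\circ e_i, \]
where $h_i$ is given by Lemma \ref{lem:nash} for $f_i$.

For this to make sense, $f_{i+1}$ must again be $A$-regular. Its distortion is at most $3C^2$. The map $f_i\circ h_i$ is $A''$-regular, with $A''$ independent of $R$. By the chain rule,
\[ \frac{\|D^2f_{i+1}\|}{\|Df_{i+1}\|}\leq CR\Big(\frac{A''C^2}{R^2}+\frac CR\Big)\leq A \]
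when $R$ is large.

For $x\in\R^k$, put $x_i=(L_0\cdots L_{i-1})^{-1}x$ and $\delta_i(x)=\|Df_i(w_0,x_i)\|$, where $w_0\in W$ is fixed. The function $\log\|Df_i\|$ is $A$-Lipschitz along paths. The point $h_i(e_i(w_0,x_{i+1}))$ lies at a distance from $(w_0,x_i)$ that is bounded independently of $R$. Hence $\delta_{i+1}(x)/\delta_i(x)$ is comparable to $1/R$. We now fix $R$ so large that, in addition,
\begin{equation}\label{eq:decay}
c\,\delta_i(x)\leq\delta_{i+1}(x)\leq\tfrac12\delta_i(x)
\end{equation}
for some $c>0$. From here on, constants may depend on $R$.

Define $\lambda$ by $\lambda^k=\Lambda^{-1}R^{1-k}$. The product of any $k$ consecutive matrices $L_i$ is $\lambda^k$ times the identity. So the maps $x\mapsto\lambda^ix_i$ are uniformly bi-Lipschitz, and $\delta_i(x)$ is comparable to $\delta_i(x')$ when $|x-x'|$ is at most a constant times $\lambda^i$.

Let $\zeta:H\times[\lambda,1]\to W\setminus\inte W_3$ be a collar with $\zeta(w,1)=w$ and $\zeta(w,\lambda)=\iota(w)$. On the shell $\lambda^{i+1}\leq r\leq\lambda^i$, put
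\[ F(w,r,x)=(f_i\circ h_i\circ\hat e_i)\big(\zeta(w,\lambda^{-i}r),\,x_{i+1}\big). \]
On the two boundary components this equals $f_i(w,x_i)$ and $f_{i+1}(w,x_{i+1})$, and it maps the shell homeomorphically onto $f_i(T)\setminus\inte f_{i+1}(T)$. So $F$ is an open embedding of $\{0<r<1\}$. In the $i$-th shell, it multiplies lengths by a factor comparable to $\lambda^{-i}\delta_i(x)$. By \eqref{eq:decay}, $F$ extends continuously to $\{r=0\}$, and it maps this set into $\bigcap_if_i(T)$.

Fix a ball of radius $\lambda/2$ centered on $\{r=0\}$. For $a=(w,r,x)$ in this ball and $0<s\leq\lambda$, define
\[ \omega_a(s)=\lambda^{-i}\delta_i(x)\,s,\qquad\text{where }\lambda^{i+1}<\max\{r,s\}\leq\lambda^i. \]
We claim that, for distinct points $a,b$ of the ball,
\begin{equation}\label{eq:main}
|F(a)-F(b)|\ \text{ is comparable to }\ \omega_a(d(a,b)).
\end{equation}
Write $b=(w',r',x')$ and $s=d(a,b)$. Since $\omega_a(s)$ and $\omega_b(s)$ are comparable, we may assume that $r'\leq r$.

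For the upper bound, join $a$ to $b$ by a geodesic if $s\leq r/2$. Otherwise move both points radially out to the level $\lambda^i$, join them there, and sum the lengths of the images using \eqref{eq:decay}.

For the lower bound, fix a large constant $C_1$.

\emph{Case 1.} Suppose that $s\leq C_1r$. Lift the segment from $F(a)$ to $F(b)$ by $F$, starting at $a$. The lift either reaches $b$ or leaves $B(a,r/2)$. So $|F(a)-F(b)|$ is at least a constant times $\lambda^{-i}\delta_i(x)\min\{s,r/2\}$.

\emph{Case 2.} Suppose that $s>C_1r$. Then $|x-x'|\geq s/2$. Let $j$ be the largest integer with $\lambda^{j+1}\geq s/C_1$. The points $z=f_j^{-1}(F(a))$ and $z'=f_j^{-1}(F(b))$ lie in $h_j(e_j(T))$, so they are at a definite distance from $\partial T$. Each $h_l\circ\hat e_l$ acts on the $\R^k$-coordinate as the contraction $L_l$, up to a bounded error. Summing these errors shows that the $\R^k$-coordinates of $z$ and $z'$ are within a bounded distance of $x_j$ and $x_j'$. For large $C_1$ it follows that $|z-z'|\geq1$. Lifting the segment by the embedding $f_j$ now shows that $|F(a)-F(b)|$ is at least a constant times $\delta_j(x)$. Since $|i-j|$ is bounded, this proves \eqref{eq:main}.

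By \eqref{eq:decay}, there are $\alpha,\beta,C_2>0$ such that, for $s\leq s'$,
\[ C_2^{-1}(s/s')^\beta\leq\omega_a(s)/\omega_a(s')\leq C_2(s/s')^\alpha. \]
Together with \eqref{eq:main}, this shows that $F$ is quasisymmetric on the ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Away from $\S^k$, the polyhedron $\Sigma^{k+1}H$ is locally bi-Lipschitz to $\R^n$. Near a point of $\S^k$, it is bi-Lipschitz to a neighborhood of a point of $\{r=0\}$ in $C(H)\times\R^k$. By Theorem \ref{thm:local}, it is therefore covered by open sets that embed quasisymmetrically in $\R^n$. Their images are open, by Theorem \ref{thm:EC} and invariance of domain. The transition maps are quasisymmetric, so these charts define a quasiconformal structure.

By Theorems \ref{thm:EC} and \ref{thm:Su}, there is a locally quasiconformal homeomorphism from this manifold onto $\S^n$. Quasiconformal maps between Euclidean domains are locally quasisymmetric. Hence this homeomorphism is locally quasisymmetric for the polyhedral metric, and by compactness it is quasisymmetric.
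\end{proof}

\subsection{Proof of Corollary \ref{cor:main}}

Let $H$ be Mazur's homology sphere and consider $\Sigma^{n-3}H$. The homeomorphism of Theorem \ref{thm:main} is bi-H\"older, because both spaces are compact and connected. Since $\pi_1(H)\neq1$ \cite{Ma}, Theorem \ref{thm:SS} excludes a bi-Lipschitz homeomorphism. \qed

\end{document}
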